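# FRÖBERG'S CONJECTURE UP TO A CONSTANT FACTOR FOR GENERIC FORMS OF ARBITRARY DEGREES

Claude

*Autonomous unpublished manuscript*

Fix a field $k$ of characteristic 0 and the standard graded ring $R:=k[X_1,\dots,X_N]$. Let $I$ be generated by generic forms $F_1,\dots,F_r$ of degrees $1\le d_1\le\dots\le d_r$. When $r\le N$ these forms are a regular sequence, so we assume $r>N$. Put
$$\Phi(z):=\frac{\prod_{i=1}^r(1-z^{d_i})}{(1-z)^N}=\sum_{j\ge0}a_jz^j,\qquad \varphi:=\min\{j\mid a_j\le 0\}.$$

The theorems of Macaulay [M], Bigatti [B] and Hulett [Hu] identify the ideals with the slowest growth and the most syzygies. The opposite extreme is the subject of Fröberg's conjecture [F], which says that
$$H_{R/I}(j)=a_j\quad\text{for } j<\varphi,\qquad H_{R/I}(j)=0\quad\text{for } j\ge\varphi .$$

The conjecture is true for $N\le3$ (Fröberg [F], Anick [A]) and for $r=N+1$ (Stanley [S]). For forms of a single degree $d$ it is true in degree $d+1$ (Hochster-Laksov [H-L]). Boij, Dannetun and Lundqvist [B-D-L] proved it in degree $d+2$ when $d>2$, and up to degree $2d-1$ when $N\gg d$. Further cases are in [Au], [M-M], [N] and [W]. For fixed $d$, Hsieh and Kothari [H-K] study the related problem of the degree needed to refute a random system of equations.

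Here we prove that there is an **absolute constant** $C$ such that, for all $N$, $r$ and $d_1,\dots,d_r$, the conjecture is true in every degree $j$ with
$$j\le\varphi/C\qquad\text{or}\qquad j>C\varphi .$$
In the first range we also obtain all the graded Betti numbers. No relation among the degrees, their number and the number of indeterminates is assumed. This is not the whole conjecture: the degrees between $\varphi/C$ and $C\varphi$ are not settled, and our $C$ is very large.

Section 1 collects the formal properties of sequences which are regular up to a given degree.

Section 2 shows that many bilinear forms can have this property (Theorem 2.5). The tool is a comparison of moments in the style of Haagerup and Thorbjørnsen [H-T].

Section 3 passes from bilinear forms to arbitrary degrees. At each scale one numerical condition gives a sequence with only Koszul syzygies in low degrees, while its failure gives an ideal containing all forms of high degree.

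Section 4 compares this condition with $\varphi$ and proves the main result (Theorem 4.2).

## 1. Some facts on $D$-regular sequences.

**Notations.** $S$ denotes a finitely generated, positively graded commutative algebra with $S_0=k$. Every element of a sequence $F=(F_1,\dots,F_r)$ of forms has an assigned positive degree, and it may be zero. $H_q(F;S)$ is the Koszul homology.

**Definition.** Let $D\ge0$ be real. The sequence $F$ is **$D$-regular** on $S$ if $H_1(F;S)_j=0$ for all $j\le D$.

**Lemma 1.1.** Let $F$ be $D$-regular on $S$, and let $P:=k[Y_1,\dots,Y_r]$ with $\deg Y_i=\deg F_i$.

i) $H_q(F;S)_j=0$ for $q\ge1$ and $j\le D$. Up to degree $D$, the Hilbert series of $S/(F)$ is that of $S$ multiplied by $\prod(1-z^{\deg F_i})$.

ii) If a sequence $G$ is $D$-regular on $P$, then $G(F)$ is $D$-regular on $S$. In particular every subsequence of $F$ is $D$-regular.

*Proof.* Let $P$ act on $S$ through $F$, and let $L\to S$ be a minimal graded free cover. Its kernel is minimally generated by $\operatorname{Tor}_1^P(S,k)=H_1(F;S)$, so the cover is bijective in degrees $\le D$. In these degrees we may therefore compute all Koszul complexes on $L$. Both statements are clear for $L$, which is a direct sum of modules $P(-a)$ with $a\ge0$. ∎

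The next lemma lets us rescale all the degrees and then raise each of them independently, at the cost of a few indeterminates.

**Lemma 1.2.** Let $E,s\ge1$ be integers. Let $Q_1,\dots,Q_r$ be $E$-regular on a standard graded polynomial ring in $m$ indeterminates, and take any integers $d_i\ge s\deg Q_i$. Put $D:=s(E+1)-1$.
Then the standard graded polynomial ring in $m+E$ indeterminates contains a $D$-regular sequence of degrees $d_1,\dots,d_r$.

*Proof.* If the indeterminates are given degree $s$, then $Q$ is $D$-regular. Since $X_1^s,\dots,X_m^s$ is a regular sequence, Lemma 1.1 shows that the forms $Q_i':=Q_i(X_1^s,\dots,X_m^s)$ are $D$-regular. Adjoin indeterminates $W_1,\dots,W_E$. The sequence $(Q',W)$ is again $D$-regular.

Choose linear forms $\ell_1,\dots,\ell_r$ in the $W$'s such that any set of at most $E$ of them is independent. Put $p_i:=d_i-\deg Q'_i$. By Lemma 1.1.ii it is enough to show that the forms $Y_i\ell_i^{p_i}$ are $D$-regular on $k[Y,W]$, where $\deg Y_i=\deg Q_i'\ge s$.

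Their Koszul complex is graded by the degrees in $Y_1,\dots,Y_r$. A nonzero component of total degree $\le D$ has its multidegree supported on a set $J$ with $|J|\le E$. It is then also a component of the Koszul complex of $(Y_i\ell_i^{p_i})_{i\in J}$. After a linear change of the $W$'s, these are monomials in disjoint sets of indeterminates, hence a regular sequence. ∎

**Remark.** Each of the conditions $H_1(F;R)_j=0$ and $(R/(F))_j=0$ is a lower bound on the ranks of matrices whose entries are integer linear forms in the coefficients of $F$. So one example over $\mathbb C$ proves the condition on a nonempty Zariski open set over every field of characteristic 0. In Sections 2 and 3 we take $k=\mathbb C$.

## 2. Comparisons between bilinear forms and Gaussian matrices.

**Lemma 2.1.** Give every $S_e$ a Hermitian inner product. Let $F_1,\dots,F_r\in S_d$, and let $F_i^*$ be the adjoint of multiplication by $F_i$. If
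$$\sum_{i,j}\big\langle [F_j^*,F_i]\,h_i,h_j\big\rangle>0\qquad\text{for all } 0\ne h\in(S_e)^r,$$
then $H_1(F;S)_{e+d}=0$.

*Proof.* Let $h$ be a syzygy orthogonal to the Koszul syzygies. Orthogonality means that $F_j^*h_i=F_i^*h_j$ for all $i,j$. Then
$$0=\Big\|\sum_iF_ih_i\Big\|^2=\sum_{i,j}\big\langle [F_j^*,F_i]h_i,h_j\big\rangle+\sum_{i,j}\|F_j^*h_i\|^2,$$
and so $h=0$. ∎

**Theorem 2.2. (Davidson-Szarek [D-S, Theorem II.13])** Let $U$ be an $M\times m$ matrix of independent real standard Gaussians, and let $x\ge0$. Each of the two events
$$\max_{\|v\|=1}\|Uv\|>\sqrt M+\sqrt m+x,\qquad \min_{\|v\|=1}\|Uv\|<\sqrt M-\sqrt m-x$$
has probability at most $e^{-x^2/2}$.

The next two statements adapt the method of [H-T] (see also Buchholz [Bu]). In both of them $x_1,\dots,x_p:V'\to V$ are linear maps between finite-dimensional Hermitian spaces, with
$$\Big\|\sum_l x_lx_l^*\Big\|\le A,\qquad\Big\|\sum_l x_l^*x_l\Big\|\le B,\qquad 0<A\le B .$$

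**Lemma 2.3.** For a permutation $\pi$ of $\{1,\dots,q\}$ put $\delta(\pi):=|\{s\mid\pi(s)\le s\}|$ and
$$Z_\pi:=\sum_{l_1,\dots,l_q}x_{l_1}x^*_{l_{\pi(1)}}\cdots x_{l_q}x^*_{l_{\pi(q)}}.$$
Then $\|Z_\pi\|\le B^q(A/B)^{\delta(\pi)}$.

*Proof.* Every summation index $l$ occurs in two factors, say $z_l$ on the left and $z_l^*$ on the right. Replace the right factor by the column operator $v\mapsto\sum_l z_l^*v\otimes e_l$, which creates a tensor factor $\mathbb C^p$. Replace the left one by the row operator $\sum_l v_l\otimes e_l\mapsto\sum_l z_lv_l$, which removes that factor. Let both act as the identity on the other tensor factors present.

This writes $Z_\pi$ as a product of $2q$ operators. The two operators belonging to one index each have norm $\|\sum z_lz_l^*\|^{1/2}$. Together they contribute at most $A$ if $z_l=x_l$, and at most $B$ if $z_l=x_l^*$. The first case occurs for exactly $\delta(\pi)$ indices. ∎

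**Proposition 2.4.** Let $g_{ilb}$ ($i\le r$, $l\le p$, $b\le M$) be independent complex standard Gaussians, and let $e_{ji}$ be the $r\times r$ matrix units. On $\mathbb C^r\otimes V$ consider
$$T:=\frac1M\sum_{i,j,b,l,l'}g_{ilb}\,\overline{g_{jl'b}}\;e_{ji}\otimes x_lx_{l'}^* .$$
Then, for every even $q\ge2$,
$$\mathbb E\,\|T-\mathbb ET\|^q\le r\,(\dim V)\,B^q(2\eta+\eta^2)^q,\qquad\text{where }\ \eta:=\frac{\sqrt{rA/B}+1+\sqrt{2q}}{\sqrt M}.$$

*Proof.* Since $T$ is self-adjoint, it is enough to bound $\mathbb E\operatorname{Tr}(T-\mathbb ET)^q$. Let $\gamma$ be the cycle $s\mapsto s+1 \pmod q$, and let $c(\pi)$ be the number of cycles of $\pi$.

We expand by Wick's formula, pairing the $\overline g$ of the $s$-th factor with the $g$ of the $\pi(s)$-th factor. Subtracting $\mathbb ET$ removes exactly the permutations with a fixed point; $\sum'$ denotes the sum over the others. The trace forces $i_s=j_{\gamma(s)}$. The pairing forces $j_s=i_{\pi(s)}$, $b_s=b_{\pi(s)}$ and $l'_s=l_{\pi(s)}$. Hence
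$$\mathbb E\operatorname{Tr}(T-\mathbb ET)^q=\sum\nolimits'_\pi M^{c(\pi)-q}\,r^{c(\gamma\pi)}\operatorname{Tr}Z_\pi .$$

If $s$ is the largest element of a cycle of $\gamma\pi$, then either $\pi(s)=q$ or $\pi(s)+1\le s$. Thus $\delta(\pi)\ge c(\gamma\pi)-1$. With $m:=\lceil rA/B\rceil$, Lemma 2.3 gives
$$\mathbb E\operatorname{Tr}(T-\mathbb ET)^q\le r\,(\dim V)\,B^q\cdot\frac1m\sum\nolimits'_\pi M^{c(\pi)-q}\,m^{c(\gamma\pi)}.\tag{1}$$

Let $U$ be as in Theorem 2.2 and put $W:=U^tU/M$. In the Wick expansion of $\mathbb E\operatorname{Tr}(W-1)^q$ all the terms are nonnegative. The pairings which always match an entry of $U^t$ with an entry of $U$ give exactly the sum in (1). So that sum is at most $m\,\mathbb E\|W-1\|^q$.

By Theorem 2.2 we have $\|W-1\|\le2\zeta+\zeta^2$ with $\zeta=(\sqrt m+\xi)/\sqrt M$, where $\xi\ge0$ is a random variable with $\mathbb P(\xi>x)\le2e^{-x^2/2}$. Integrating, $\mathbb E\,\xi^{2q}\le2^{q+1}q!\le(2q)^q$. Hence the $L^{2q}$-norm of $\zeta$ is at most $\eta$, and the $L^q$-norm of $\|W-1\|$ is at most $2\eta+\eta^2$. ∎

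**Theorem 2.5.** There is an absolute integer $K$ with the following property. Let $E\ge1$ and $K\le u\le v\le u^2$ be integers. Then $\mathbb C[X_1,\dots,X_{uE},Y_1,\dots,Y_{vE}]$, with the standard grading, contains an $E$-regular sequence of $r=\lfloor uvE/K\rfloor$ forms which are bilinear in $X$ and $Y$.

*Proof.* Use the Fischer inner product, for which $X_l^*=\partial/\partial X_l$ and $Y_b^*=\partial/\partial Y_b$. Take
$$F_i:=\frac1{\sqrt{uvE^2}}\sum_{l,b}g_{ilb}X_lY_b$$
with independent complex standard Gaussian coefficients. We have
$$(X_{l'}Y_{b'})^*X_lY_b=(\delta_{ll'}+X_lX_{l'}^*)(\delta_{bb'}+Y_bY_{b'}^*).$$
Therefore $\sum e_{ji}\otimes[F_j^*,F_i]=T_0+T_X+T_Y$, where on polynomials of degree $\le E$ each summand is an operator as in Proposition 2.4:

- For $T_0$ we have $V=\mathbb C$, $p=1$, $A=B=1$ and $M=uvE^2$.
- For $T_X$ the spaces $V$ and $V'$ consist of the polynomials in $X$ of degree $\le E$ and $\le E-1$, and $x_l=X_l/\sqrt{uE}$. In degree $e$ we have $\sum X_lX_l^*=e$ and $\sum X_l^*X_l=uE+e$. So we take $A=1/u$, $B=2$ and $M=vE$. This operator acts as the identity on the factor $\mathbb C[Y]$.
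- For $T_Y$ we exchange $X$ with $Y$ and $u$ with $v$.

In all three cases $rA/(BM)\le1/K$ and $M\ge uE$. If $K\ge6$, then
$$\dim V\le\binom{vE+E}{E}\le(6v)^E\le u^{3E}\qquad\text{and}\qquad 3r<u^{5E}.$$
Choose $q:=2\lceil4E\log_2u\rceil$, so that $2^q>3r\dim V$ and $q\le10E\log_2u$. By Markov's inequality there are coefficients $g_{ilb}$ for which all three operators satisfy $\|T-\mathbb ET\|\le4(2\eta_0+\eta_0^2)$, where
$$\eta_0:=\frac1{\sqrt K}+\frac{1+\sqrt{20\log_2u}}{\sqrt u}.$$
Fix $K$ so large that $12(2\eta_0+\eta_0^2)<1$ for all $u\ge K$. Since $\mathbb ET_0=1$, $\mathbb ET_X\ge0$ and $\mathbb ET_Y\ge0$, the operator $T_0+T_X+T_Y$ is positive definite in degrees $\le E$. Now apply Lemma 2.1. ∎

**Corollary 2.6.** Let $w,E\ge1$ be integers. The standard graded polynomial ring in $25KwE$ indeterminates contains an $E$-regular sequence which has at least $w^jE$ forms of degree $j$ for every $j=1,\dots,E$.

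*Proof.* Call a list of $5Kw^jE$ forms of degree $j$ a *packet* of degree $j$. We start with the sequence of the indeterminates, divided into five packets of degree 1.

For $j=2,\dots,E$ in turn, put $j_1:=\lfloor j/2\rfloor$ and $j_2:=\lceil j/2\rceil$, and pick two different packets of degrees $j_1$ and $j_2$ in the current sequence. Theorem 2.5, with $u=5Kw^{j_1}$ and $v=5Kw^{j_2}$, gives $25Kw^jE$ bilinear forms. Evaluate them on the two packets, and replace these two packets by the resulting five packets of degree $j$.

The Koszul homology of bilinear forms is bigraded. So they remain $E$-regular when $X$ and $Y$ get degrees $j_1$ and $j_2$, and also when new indeterminates are adjoined to both the ring and the sequence. By Lemma 1.1.ii the new sequence is $E$-regular.

Packets of degree $i$ are used only at the steps $2i-1$, $2i$ and $2i+1$, at most four in all. Hence every step is possible, and a packet of each degree is left at the end. ∎

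## 3. Sequences of forms of given degrees.

Our first $N$ forms will be the powers $X_i^{d_i}$. Throughout this section
$$S:=\mathbb C[X_1,\dots,X_N]/(X_1^{d_1},\dots,X_N^{d_N}),\qquad\mu(t):=\sum_{i=1}^N\min(d_i-1,t)\quad(t>0).$$
We begin by showing that, in low degrees, $S$ is free over a large polynomial ring. The proof uses the $\mathfrak{sl}_2$-structure of $S$, familiar from [S] and [Wa].

**Proposition 3.1.** There is an absolute constant $c_1>0$ such that, for every $t>0$, the ring $S$ contains a $c_1\mu(t)$-regular sequence of $\lfloor c_1\mu(t)/t\rfloor$ linear forms.

*Proof.* For $t\le1$ we have $\mu(t)=t\mu(1)$, so we may assume $t\ge1$. Put $\mu:=\mu(t)$ and $n:=\lfloor c_1\mu/t\rfloor$, and assume $n\ge1$.

Give $X_i$ the weight $\min(d_i-1,t)$. Partition the indeterminates greedily into $G$ groups, each of total weight in $[t,3t)$. Then $G\ge\mu/(3t)\ge n/(3c_1)$. For a group $g$ put
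$$\sigma_g:=\sum_{i\in g}(d_i-1)\ge t,\qquad L_g:=\sigma_g^{-1/2}\sum_{i\in g}X_i .$$

We claim that, if $c_1$ is small enough, there is a real $G\times n$ matrix $U$ such that
$$\sum_{g\in J}|(Uv)_g|^2<\tfrac12\|Uv\|^2\qquad\text{whenever }|J|=2n\text{ and }0\ne v\in\mathbb C^n.\tag{2}$$
Take $U$ Gaussian, and apply Theorem 2.2 to $U$ and to its submatrices $U_J$. Outside an event of probability at most $e^{-G/200}+\binom G{2n}e^{-G/8}$, every unit vector $v$ and every $J$ satisfy
$$\|Uv\|\ge0.9\sqrt G-\sqrt n,\qquad\|U_Jv\|\le0.5\sqrt G+\sqrt{2n}+\sqrt n .$$
Since $G\ge1/(3c_1)$ and $n/G\le3c_1$, for small $c_1$ this probability is less than 1 and these bounds imply (2).

On $\mathbb C[X_i]/(X_i^{d_i})$ make the powers of $X_i$ orthogonal, with $\|X_i^{m+1}\|^2=(m+1)(d_i-1-m)\|X_i^m\|^2$. Then $[X_i^*,X_i]$ multiplies $X_i^m$ by $d_i-1-2m$. Give $S$ the tensor product inner product. For $g\ne g'$ we have $[L_g^*,L_{g'}]=0$. The operator $[L_g^*,L_g]$ multiplies a nonzero monomial $x$ by $1-2w_g(x)$, where $w_g(x)\in[0,1]$ is the degree of $x$ in the group $g$ divided by $\sigma_g$.

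Put $\ell_i:=\sum_gU_{gi}L_g$ for $i\le n$. Let $e\le c_1\mu$, and expand $0\ne h\in(S_e)^n$ in monomials as $h=\sum_x v_x\,x$ with $v_x\in\mathbb C^n$. Then
$$\sum_{i,j}\big\langle[\ell_j^*,\ell_i]h_i,h_j\big\rangle=\sum_x\|x\|^2\sum_g\big(1-2w_g(x)\big)\,|(Uv_x)_g|^2 .$$
We have $\sum_gw_g(x)\le e/t<n+1\le2n$. So $\sum_gw_g(x)|(Uv_x)_g|^2$ is at most the sum of the $2n$ largest numbers $|(Uv_x)_g|^2$. By (2) the displayed expression is positive, and Lemma 2.1 applies. ∎

**Definition.** A **scale** is a number $t>0$ with $\mu(t)<\sum_{i\le N}(d_i-1)$, that is, with $t<d_N-1$. Given a scale, put $\mu:=\mu(t)$, $s:=\max(1,\lfloor t/2\rfloor)$ and
$$r_j:=\big|\{\,i>N\mid d_i\le2\mu,\ \lfloor d_i/s\rfloor=j\,\}\big| .$$
The scale is **sparse** if
$$r_j\le\frac\mu s\Big(\frac{60s}t\Big)^j\qquad\text{for all }j\ge2 .$$

**Remark.** For every scale we have $s/t>1/4$, and $d_i\ge2s$ for all $i>N$. If $s\ge2$, then $s/t\le1/2$.

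From now on we fix an absolute constant $\varepsilon>0$ with
$$\varepsilon\le\min(1/8,\,c_1)\qquad\text{and}\qquad3240K\varepsilon^{1/3}\le c_1 .$$

**Proposition 3.2.** If the scale $t$ is sparse, then $R$ contains an $\varepsilon\mu$-regular sequence of degrees $d_1,\dots,d_r$, and $\varphi>\varepsilon\mu$.

*Proof.* Put $F_i:=X_i^{d_i}$ for $i\le N$. Put $F_i:=0$ for those $i>N$ with $d_i>\varepsilon\mu$, since they play no role in degrees $\le\varepsilon\mu$. Let $\mathcal J$ be the set of the remaining indices, and let $E:=\lfloor\varepsilon\mu/s\rfloor$.

If $E=0$, then $\mathcal J$ is empty. In this case $F$ is $\varepsilon\mu$-regular, and $a_j=\dim S_j>0$ for $j\le\varepsilon\mu$.

Now let $E\ge1$, so that $E\ge\varepsilon\mu/(2s)$. Put
$$w:=\Big\lceil\frac{60s}{t}\,\varepsilon^{-2/3}\Big\rceil\le\frac{120s}{t}\,\varepsilon^{-2/3}.$$
For $j\ge2$ we get
$$w^jE\ \ge\ \frac{\varepsilon^{-1/3}}2\cdot\frac\mu s\Big(\frac{60s}t\Big)^j\ \ge\ r_j .$$
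Every $i\in\mathcal J$ has $2\le\lfloor d_i/s\rfloor\le E$. So Corollary 2.6 gives an $E$-regular sequence of degrees $(\lfloor d_i/s\rfloor)_{i\in\mathcal J}$ in $25KwE$ indeterminates. Since $s(E+1)>\varepsilon\mu$, Lemma 1.2 turns it into an $\varepsilon\mu$-regular sequence $(G_i)_{i\in\mathcal J}$ of degrees $d_i$ in $n:=25KwE+E$ indeterminates. It stays $\varepsilon\mu$-regular when one more indeterminate is adjoined to both the ring and the sequence.

We have
$$n+1\le27KwE\le3240K\varepsilon^{1/3}\mu/t\le c_1\mu/t .$$
So Proposition 3.1 gives linear forms $\ell_1,\dots,\ell_{n+1}\in R$ which are $\varepsilon\mu$-regular on $S$. For $i\in\mathcal J$ put $F_i:=G_i(\ell_1,\dots,\ell_n)$. By Lemma 1.1.ii these forms, together with $\ell_{n+1}$, are $\varepsilon\mu$-regular on $S$. As $F_1,\dots,F_N$ is a regular sequence, $(F_1,\dots,F_r,\ell_{n+1})$ is $\varepsilon\mu$-regular on $R$. This proves the first statement.

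By Lemma 1.1.i the series $(1-z)\Phi(z)$ agrees with the Hilbert series of $R/(F,\ell_{n+1})$ up to degree $\varepsilon\mu$. Summing its coefficients gives $a_j\ge1$ for $j\le\varepsilon\mu$. ∎

At a scale which is not sparse, a monomial construction modelled on Turán's graphs is enough.

**Proposition 3.3.** If the scale $t$ is not sparse, then there are forms of degrees $d_1,\dots,d_r$ whose ideal contains every form of degree greater than $4\mu$.

*Proof.* Choose $j\ge2$ with $r_j>(\mu/s)(60s/t)^j$. Since $r_j>0$ we have $js\le2\mu$, and so $s\le\mu$. Put $p:=j$ if $s=1$, and $p:=j+1$ if $s\ge2$. Each index counted by $r_j$ then has $d_i\le ps$.

Call $X_i$ *large* if $d_i-1>t$, and *small* otherwise. If there are $n$ large indeterminates, then
$$\mu=nt+\sum_{X_i\text{ small}}(d_i-1).$$
Hence we can divide the large indeterminates into $G:=\lceil\mu/(ps)\rceil\le2\mu/s$ groups, possibly empty, each of size at most $b:=\lceil ps/t\rceil$.

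Consider the $s$-th powers of all monomials of degree $p$ whose indeterminates lie in a single group. Their number is at most
$$G\binom{b+p-1}p\le\frac{2\mu}s\Big(e\big(1+\tfrac st\big)\Big)^p\le\frac{2\mu}s\Big(\frac{14s}t\Big)^p\le\frac{14\mu}s\Big(\frac{14s}t\Big)^j<r_j .$$
So we can assign to each of these powers its own index $i$ counted by $r_j$, and take as $F_i$ a divisor of it of degree $d_i$. Put $F_i:=X_i^{d_i}$ for $i\le N$, and let the other forms be zero.

If $\prod X_i^{m_i}\notin(F)$, then $m_i\le d_i-1$ for all $i$, and $\sum_{i\in g}\lfloor m_i/s\rfloor\le p-1$ for each group $g$. Its degree is therefore at most
$$\sum_{X_i\text{ small}}(d_i-1)+n(s-1)+Gs(p-1)\ \le\ \mu+\mu+s(p-1)\ \le\ 4\mu .\qquad∎$$

## 4. Hilbert functions and Betti numbers of generic forms.

It remains to find a sparse scale, using only the positivity of $a_0,\dots,a_{\varphi-1}$.

**Lemma 4.1.** If $\varphi\ge2$, there is a sparse scale $t$ with $\mu(t)=\varphi/4$.

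*Proof.* Dividing $\Phi$ by $\prod_{i>N}(1-z^{d_i})$, we see that $\prod_{i\le N}(1+z+\dots+z^{d_i-1})$ has positive coefficients in all degrees less than $\varphi$. Thus $\sum_{i\le N}(d_i-1)\ge\varphi-1>\varphi/4$. By continuity there is a scale $t$ with $\mu=\mu(t)=\varphi/4$.

Put $\tau:=t/(1+t)$. Let $\xi$ be the random integer in $[0,\varphi)$ with $\mathbb P(\xi=j)$ proportional to $a_j\tau^j$, and put
$$w_m:=\tau^m\,\mathbb P(\xi<\varphi-m)\qquad(m\ge1).$$
This sequence is nonincreasing and eventually zero. The logarithmic derivative of $\Phi$ gives
$$z\Phi'=\Phi\cdot\Big(\sum_{i\le N}\sum_{m\ge1}c_{im}z^m-\sum_{i>N}\sum_{m\ge1}d_iz^{md_i}\Big),$$
where $c_{im}=1-d_i$ if $d_i$ divides $m$, and $c_{im}=1$ otherwise. Keep the terms of degree less than $\varphi$, evaluate at $z=\tau$, and divide by $\sum_{j<\varphi}a_j\tau^j$. We obtain
$$\mathbb E\,\xi+\sum_{i>N}\sum_{m\ge1}d_iw_{md_i}=\sum_{i\le N}\sum_{m\ge1}c_{im}w_m .\tag{3}$$

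On one hand, $\sum_mc_{im}w_m\le\sum_{m\ge1}\tau^m=t$. On the other hand the partial sums of $(c_{im})_m$ lie in $[0,d_i-1]$, so summation by parts gives $\sum_mc_{im}w_m\le d_i-1$. Hence the right side of (3) is at most $\mu$.

In particular $\mathbb E\,\xi\le\varphi/4$, and Markov's inequality gives $\mathbb P(\xi<\varphi/2)\ge1/2$. So $w_m\ge\tau^m/2$ for $m\le\varphi/2=2\mu$. Using (3) again,
$$\sum_{i>N,\ d_i\le2\mu}d_i\,\tau^{d_i}\le2\mu .\tag{4}$$

Suppose $\lfloor d_i/s\rfloor=j\ge2$. If $s=1$, then $t<4$ and $\tau^{-d_i}=(1+1/t)^j\le(5/t)^j$. If $s\ge2$, then $\tau^{-d_i}\le e^{(j+1)s/t}\le e^j$. In both cases $\tau^{-d_i}\le(60s/t)^j$. Since $d_i\ge2s$, inequality (4) gives $r_j\le(\mu/s)(60s/t)^j$. ∎

**Theorem 4.2.** There is an absolute constant $C$ with the following property. Let $k$ have characteristic 0, let $r>N$, and let $I\subseteq k[X_1,\dots,X_N]$ be generated by generic forms $F_1,\dots,F_r$ of arbitrary positive degrees. Then:

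i) for $j\le\varphi/C$ we have $H_{R/I}(j)=a_j$, and $H_q(F;R)_j=0$ for all $q\ge1$;

ii) for $j>C\varphi$ we have $H_{R/I}(j)=0$.

In particular Fröberg's conjecture holds in all these degrees.

*Proof.* Put $C:=4/\varepsilon$. By the Remark of Section 1, one complex example is enough for each statement.

i) If $\varphi=1$ only $j=0$ occurs, and there is nothing to prove. Otherwise Lemma 4.1 and Proposition 3.2 give a $(\varphi/C)$-regular sequence of degrees $d_1,\dots,d_r$. Now apply Lemma 1.1.i.

ii) If $\varphi/\varepsilon\ge\sum_{i\le N}(d_i-1)$, the powers $X_1^{d_1},\dots,X_N^{d_N}$ already give the statement. Otherwise there is a scale $t$ with $\mu(t)=\varphi/\varepsilon$. If it were sparse, Proposition 3.2 would give $\varphi>\varphi$. So it is not sparse, and Proposition 3.3 applies with $4\mu=C\varphi$. ∎

**Corollary 4.3.** With the same hypotheses,
$$\lfloor\varphi/C\rfloor\le\operatorname{reg}(R/I)\le C\varphi .$$
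Moreover, for all $q$ and all $j\le\varphi/C$,
$$\beta_{q,j}(R/I)=\Big|\Big\{J\subseteq\{1,\dots,r\}\ \Big|\ |J|=q,\ \sum_{i\in J}d_i=j\Big\}\Big| .$$

*Proof.* The regularity of the Artinian ring $R/I$ is its top degree, so the first statement follows from Theorem 4.2. The Koszul complex of $F$ is a complex of free modules whose differentials have entries in $(X_1,\dots,X_N)$. By Theorem 4.2.i it resolves $R/I$ in degrees $\le\varphi/C$. So in these degrees it is the minimal free resolution. ∎

**Remark.** As an example, take at most $2N$ forms of degree $d\ge2$. The scale $t=(d-1)/2$ is sparse, because $r_j\le N=\mu/t$. So the Hilbert function and the Betti numbers are the expected ones up to degree $\varepsilon N(d-1)/2$, uniformly in $N$ and $d$.
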